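\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\cone}{\mathcal{C}}
\newcommand{\tube}{\mathcal{T}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\sV}{\mathscr{V}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\sS}{\mathscr{S}_\rho}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Operator product expansions and composite fields\\ from the Wightman axioms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The operator product expansion is a basic tool of quantum field theory, but its general non-perturbative derivations rely on additional hypotheses, such as conformal symmetry or phase space bounds. In this paper, the products of an arbitrary scalar Wightman field are studied at short distance without any such hypothesis. It is shown that each product is equal, up to a remainder of infinite order, to an absolutely convergent series of pointlike and mutually local tensor fields. These composite fields are operator-valued ultradistributions, of any Gevrey order less than two, on a common invariant domain. Applied once to the vacuum they span a dense subspace, so that every bound state has a local interpolating field. An example shows that the series cannot in general be reduced to finitely many terms at each order.
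\end{abstract}

\section{Introduction}

Quantum fields are distributions, and their products are singular at coinciding points. In 1969, Wilson~\cite{Wilson} proposed to describe these singularities by an expansion
\[
\phi(x_1)\cdots\phi(x_n)\approx\sum_k C_k(\xi)\,O_k(x),
\]
where $x$ is the mean of the points, $\xi$ stands for their differences, the $C_k$ are numerical distributions and the $O_k$ are again local fields. This expansion holds to all orders of perturbation theory~\cite{Hollands,HollandsKopper}, and Hollands and Wald~\cite{HW1,HW2} adopt it as an axiom.

The question whether it follows from general principles is almost as old as the expansion. Wilson and Zimmermann~\cite{WZ} derived it in the Wightman framework from additional assumptions on the short-distance behaviour of matrix elements (see also~\cite{OZ}). Schlieder and Seiler~\cite{SS} related such assumptions to the four-point function. In conformal theories, the expansion converges on the vacuum~\cite{Luscher,Mack}. The most general result known to us is due to Bostelmann~\cite{Bostelmann}. He proved the expansion for local nets satisfying a phase space condition, and remarked that the Wightman axioms alone seem too weak. A similar question arises for bound states, since Zimmermann's construction of a local field for a composite particle~\cite{Zimmermann} assumes that a short-distance limit exists.

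The difficulty lies in the locality of the $O_k$. A product smeared over a small region is only localized in that region, and it diverges when the region shrinks. Apart from $\phi$ and its derivatives, the axioms mention no field at a point that could absorb this divergence. Our aim is to construct such fields in every theory. The price is that they are strictly localizable fields in the sense of Jaffe~\cite{Jaffe}, rather than tempered distributions.

The results are the following. Let $\phi$ be a hermitian scalar Wightman field on four-dimensional Minkowski space, with vacuum $\Omega$. For $n\ge2$ we put $D=4(n-1)$, $x=(x_1+\dots+x_n)/n$, $\xi_j=x_{j+1}-x_j$ and
\[
\Pi(g;f)=\int\phi(x_1)\cdots\phi(x_n)\,f(x)\,g(\xi)\,dx_1\cdots dx_n,
\qquad g_\eps(\xi)=\eps^{-D}g(\xi/\eps).
\]
By a \emph{tensor field} we mean a linear combination of the components of a field that transforms under a finite-dimensional representation of the Lorentz group.

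\begin{thm}\label{main1}
Let $1<s<2$. There are a test function space $\sS$ containing the compactly supported Gevrey functions of order $s$, a dense Poincar\'e invariant domain $\sD$ containing $\Omega$, and a family of \emph{composite fields} containing $1$ and $\phi$, with the following properties.
\begin{itemize}
\item[(i)] Each composite field $O$ is translation covariant, its adjoint is a composite field, and $O(f)$ maps $\sD$ into itself and depends continuously on $f\in\sS$. Any two composite fields commute when their test functions have spacelike separated compact supports.
\item[(ii)] For each $n\ge2$ there are composite tensor fields $O_k$ and tempered distributions $C_k$ such that, for all $g\in\calS(\R^D)$, $f\in\sS$ and $\Phi\in\sD$,
\[
\Pi(g_\eps;f)\Phi=\sum_k C_k(g_\eps)\,O_k(f)\Phi+O(\eps^\infty)\qquad(\eps\to0).
\]
The series converges absolutely. The remainder is estimated in norm, and the estimate persists after applying any product of smeared composite fields.
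\end{itemize}
\end{thm}

At bounded energy, composite fields approximate a product at any distance. This gives a general form of the correspondence between states and fields.

\begin{thm}\label{main2}
For each $g\in\calS(\R^D)$ there are composite tensor fields $O_j$ such that $O_j(f)\Phi\to\Pi(g;f)\Phi$ for all $f\in\sS$ and $\Phi\in\sD$ of finite energy. The vectors $O(f)\Omega$, where $O$ is a composite tensor field and $f\in\sS$, span a dense subspace. In particular, every particle of the theory, elementary or not, has a local interpolating tensor field.
\end{thm}

Theorem~\ref{main1} does not say that finitely many terms suffice for each order in $\eps$. We shall see that this stronger statement is false in general.

The construction rests on one observation. A differential operator of infinite order is local if its symbol is an entire function of order less than one. Such a symbol can decrease rapidly along a half-line, provided that its order is at least $1/2$. By positivity of the energy, a product of fields is singular only because of momenta that lie near a proper cone. Thus, it can be regularized by an operator which does not enlarge its localization.

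The plan is as follows. We first attach fields to kernels in momentum space and we build an invariant domain. Then we show that entire kernels give pointlike fields, and we construct a pointlike approximation of any product. The next section decomposes these fields into tensor fields by means of complex Lorentz transformations. In the last part we assemble the proofs of the two theorems and we give the counterexample.

\section{Products of fields}

In this section, we recall the properties of Wightman fields that will be needed, and we describe the spaces in which all limits are taken.

\subsection{What is known about Wightman fields}

We write $p\cdot x$ for the Minkowski product, $|p|$ for the Euclidean norm, $V_+$ for the open forward cone and $e_0$ for the unit time vector. The proper orthochronous Lorentz group is $L$, and the translations are $U(a)=e^{i\mathsf P\cdot a}$. The Fourier transform is $\hat f(p)=\int e^{ip\cdot x}f(x)\,dx$, and similarly for several vector variables. The letters $C$ and $c$ denote positive constants which may change from line to line.

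For $h\in\calS(\R^{4k})$, let $\phi^k(h)$ be the product $\phi(x_1)\cdots\phi(x_k)$ smeared with $h$. The following facts are standard~\cite[Ch.~3]{SW}.
\begin{itemize}
\item[(W1)] The vectors $\phi^k(h)\Omega$ depend continuously on $h$ and span a dense space $\sV$. Moreover, $\phi^k(h)\phi^l(h')\Omega=\phi^{k+l}(h\otimes h')\Omega$.
\item[(W2)] For $\chi\in C_c^\infty(\R^4)$, the operator $\chi(\mathsf P)$ acts on $\phi^k(h)\Omega$ by multiplying $\hat h$ by $\chi(p_1+\dots+p_k)$.
\item[(W3)] $\phi^k(h)\Omega=0$ if $\hat h$ vanishes near the set where $p_j+\dots+p_k\in\overline V_+$ for all $j$.
\end{itemize}
We put $\|h\|_N=\max_{|\alpha|\le N}\sup_p(1+|p|)^N|\partial^\alpha\hat h(p)|$. Let $\sV_m$ be the space of vectors $\Phi=\sum_{k\le m}\phi^k(h_k)\Omega$, with the seminorms
\[
\|\Phi\|_{m,N}=\inf\max_k\|h_k\|_N,
\]
the infimum being over all representations of $\Phi$. By (W1), $\sV_m$ is a quotient of a Fr\'echet space by a closed subspace. Hence it is a Fr\'echet space, continuously embedded in the Hilbert space.

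We say that $f$ has \emph{energy at most $E$} if $\hat f$ is supported in the ball $|p|\le E$. We say the same of $\Phi$ if its spectral support for $\mathsf P$ lies in that ball. We always take $E\ge1$.

\subsection{Kernels}

The Fourier transform of $f(x)g(\xi)$ is $\hat f(p)\hat g(q)$, where
\[
p=p_1+\dots+p_n,\qquad q_j=p_{j+1}+\dots+p_n-\frac{n-j}{n}\,p\quad(1\le j<n).
\]
Let $\cone=\overline V_+^{\,n-1}\subset\R^D$, and let $\cone_E$ be the set of points at a distance at most $4nE$ from $\cone$. We choose smooth functions $\psi_E$ supported in $\cone_E$, equal to 1 up to the distance $3nE$ from $\cone$, and with derivatives bounded uniformly in $E$. A \emph{kernel} is a smooth function $K$ on $\R^D$ for which all the numbers
\[
\|K\|_{E,N}=\max_{|\alpha|\le N}\sup_{q\in\cone_E}(1+|q|)^N|\partial^\alpha K(q)|
\]
are finite. No condition is imposed on the growth of $K$ away from $\cone$.

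\begin{lem}
Let $K$ be a kernel, and let $f$ and $\Phi\in\sV_m$ have energy at most $E$. Define $[K](f)\Phi=\Pi(g;f)\Phi$, where $\hat g=\psi_EK$. This vector does not depend on the choice of $E$ and $\psi_E$, and
\begin{equation}\label{basic}
\|[K](f)\Phi\|_{m+n,N}\le C_{n,N}\,\|K\|_{E,N}\,\|f\|_N\,\|\Phi\|_{m,N}.
\end{equation}
For $g\in\calS(\R^D)$ we have $[\hat g](f)\Phi=\Pi(g;f)\Phi$.
\end{lem}

\begin{proof}
By (W2), we can represent $\Phi$ by functions whose total momentum $p'$ satisfies $|p'|\le2E$. By (W3), $\Pi(g;f)\Phi$ only depends on $\hat g$ near the points $q$ such that, for some $|p|\le E$ and $|p'|\le 2E$,
\[
q_j+\frac{n-j}{n}\,p+p'\in\overline V_+\qquad(1\le j<n).
\]
These points are at a distance less than $3nE$ from $\cone$. This proves the first and last assertions. The estimate follows from (W1) and Leibniz' rule, applied to an arbitrary representation of $\Phi$.
\end{proof}

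\subsection{An invariant domain}

We fix $\rho$ with $1/2<\rho<1/s$. Consider the bilinear maps $(f,\Phi)\mapsto O(f)\Phi$, defined for $f\in\calS(\R^4)$ and $\Phi\in\sV$ of finite energy, which send $\Phi\in\sV_m$ to a vector of $\sV_{m+n}$. For $c>0$, let $|O|_{m,N,c}$ be the smallest constant such that
\[
\|O(f)\Phi\|_{m+n,N}\le|O|_{m,N,c}\;e^{cE^\rho}\,\|f\|_N\,\|\Phi\|_{m,N}
\]
whenever $f$ and $\Phi$ have energy at most $E$. The maps for which all these seminorms are finite form a Fr\'echet space $\sB_n$. The Lorentz group acts on it by the continuous operators
\[
O^\Lambda(f)=U(\Lambda)\,O(f\circ\Lambda)\,U(\Lambda)^{-1}.
\]

Similarly, $\sK$ is the space of kernels for which all the seminorms $\sup_Ee^{-cE^\rho}\|K\|_{E,N}$ are finite. By \eqref{basic}, $K\mapsto[K]$ is continuous from $\sK$ to $\sB_n$, and we have $[K]^\Lambda=[K\circ\Lambda^{-1}]$. We write $\Pi(g)=[\hat g]$, and we denote by $\sP_n$ the closure of $\{\Pi(g):g\in\calS(\R^D)\}$ in $\sB_n$. For $n=0$ and $n=1$, $\sP_n$ consists of the multiples of $1$ and of $\phi$ respectively.

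Two properties of $\Pi(g)$ pass to the limit. Every $O\in\sP_n$ is translation covariant, and the spectral support of $O(f)\Phi$ lies in the sum of $\operatorname{supp}\hat f$ and the spectral support of $\Phi$.

Choose $\chi\in C_c^\infty(\R^4)$ with $\sum_{j\in\mathbb Z^4}\chi(p-j)=1$. We put $\hat f_j(p)=\chi(p-j)\hat f(p)$ and $\Phi_j=\chi(\mathsf P-j)\Phi$. The Fr\'echet spaces $\sS\subset\calS(\R^4)$ and $\sD_m\subset\sV_m$ are defined by the finiteness of the seminorms
\[
\sum_je^{b|j|^\rho}\|f_j\|_N,\qquad\sum_je^{b|j|^\rho}\|\Phi_j\|_{m,N}\qquad(b>0,\ N\ge0).
\]
Both spaces are Poincar\'e invariant, and their elements of finite energy are dense in them. Since $\rho<1/s$, the space $\sS$ contains the compactly supported Gevrey functions of order $s$. We put $\sD=\bigcup_m\sD_m$.

\begin{lem}\label{domain}
The formula $O(f)\Phi=\sum_{i,j}O(f_i)\Phi_j$ defines a continuous trilinear map $\sP_n\times\sS\times\sD_m\to\sD_{m+n}$. For $O=\Pi(g)$ it gives the usual operator $\Pi(g;f)$.
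\end{lem}

\begin{proof}
The function $f_i$ and the vector $\Phi_j$ have energy at most $|i|+|j|+C$. The piece of index $l$ of $O(f_i)\Phi_j$ vanishes unless $|l-i-j|\le C$. By (W2), the operators $\chi(\mathsf P-l)$ are bounded for $\|\cdot\|_{m+n,N}$ uniformly in $l$. Since $t\mapsto t^\rho$ is subadditive,
\[
\sum_le^{b|l|^\rho}\|(O(f_i)\Phi_j)_l\|_{m+n,N}\le C\,|O|_{m,N,1}\,e^{(b+1)(|i|^\rho+|j|^\rho)}\,\|f_i\|_N\,\|\Phi_j\|_{m,N}.
\]
It remains to sum over $i$ and $j$. The last assertion follows from (W1).
\end{proof}

\section{Pointlike fields}

We now say what it means for an element of $\sP_n$ to be localized at a point. The definition is modelled on that of Fredenhagen and Hertel~\cite{FH} for nets of bounded operators.

\begin{dfn}
Let $\sF_n$ be the intersection, over all $\delta>0$, of the closures in $\sB_n$ of the spaces $\{\Pi(g):g\in C_c^\infty(\{|\xi|<\delta\})\}$. We put $\sF_0=\sP_0$ and $\sF_1=\sP_1$. An element $O\in\sF_n$ is a \emph{composite field} if there is $O^*\in\sF_n$ such that
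\[
\langle O(f)\Phi,\Psi\rangle=\langle\Phi,O^*(\bar f)\Psi\rangle\qquad(f\in\sS,\ \Phi,\Psi\in\sD).
\]
\end{dfn}

The space $\sF_n$ is a closed and Lorentz invariant subspace of $\sP_n$. By density, it suffices to check the last identity at finite energy.

\begin{lem}\label{local}
If $O\in\sF_n$, $O'\in\sF_{n'}$ and $f,f'\in\sS$ have spacelike separated compact supports, then $O(f)$ and $O'(f')$ commute on $\sD$.
\end{lem}

\begin{proof}
If $g$ and $g'$ are supported in sufficiently small balls, then $\Pi(g;f)$ and $\Pi(g';f')$ commute by locality of $\phi$. Lemma~\ref{domain} allows us to pass to the limit.
\end{proof}

Reversing the order of the points $x_j$ leaves $x$ unchanged and replaces $\xi$ by
\[
\check\xi=(-\xi_{n-1},\dots,-\xi_1).
\]
It follows that the adjoint of $[K]$ is $[K^*]$, where $K^*(q)=\overline{K(q_{n-1},\dots,q_1)}$. The next lemma is our source of composite fields.

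\begin{lem}\label{entire}
Assume that $K\in\sK$ extends to an entire function with $|K(z)|\le Ce^{C|z|^\mu}$ for some $\mu<1$. Then $[K]$ is a composite field.
\end{lem}

\begin{proof}
Take $\mu<\mu'<1$ and a Gevrey function $u$ of order $1/\mu'$, supported in the unit ball of $\R^D$ and of integral 1. Integration by parts gives $|\hat u(z)|\le Ce^{|\operatorname{Im}z|-c|z|^{\mu'}}$ on $\C^D$. Thus, $K_\delta(z)=K(z)\hat u(\delta z)$ is $O\big((1+|z|)^{-M}e^{\delta|\operatorname{Im}z|}\big)$ for every $M$. By the Paley--Wiener theorem, $K_\delta$ is the Fourier transform of a smooth function supported in $|\xi|\le\delta$.

For real $q$ we have $|\hat u(\delta q)-1|\le C\delta|q|$, and the derivatives of $\hat u(\delta q)$ are $O(\delta)$. Hence
\[
\|K_\delta-K\|_{E,N}\le C\delta\,\|K\|_{E,N+1},
\]
so that $K_\delta\to K$ in $\sK$ and $[K]\in\sF_n$. The same argument applies to $K^*$.
\end{proof}

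\section{Normal products}

The goal of this section is to replace $\hat g$ by an entire kernel of order $1/2$, with an error that is negligible at short distance. We use the representation of a function on a half-line in terms of $\cos(\tau\sqrt t)$, which is familiar from the transmutation method~\cite{Kannai}.

\subsection{One variable}

For $G\in\calS(\R)$, the function $v\mapsto G(v^2)$ is an even Schwartz function. Thus, there is an even $H\in\calS(\R)$, depending linearly and continuously on $G$, such that
\[
G(t)=\int H(\tau)\cos(\tau\sqrt t)\,d\tau\qquad(t\ge0).
\]
Fix an even $\kappa\in C_c^\infty(-1,1)$ equal to 1 near 0, and define
\[
TG(z)=\int\kappa(\tau)H(\tau)\cos(\tau\sqrt z)\,d\tau .
\]
This is an entire function of $z$, bounded by $Ce^{\sqrt{|z|}}$. With $t_\pm=\max(\pm t,0)$, we put
\[
|u|_N=\max_{j\le N}\sup_{t\in\R}(1+|t|)^Ne^{-2\sqrt{t_-}}|u^{(j)}(t)|,\qquad G^\eps(t)=G(\eps t).
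\]

\begin{lem}\label{onedim}
For all $N$ and $M$ there is a continuous seminorm $\fp$ on $\calS(\R)$ such that $|TG^\eps-G^\eps|_N\le\eps^M\fp(G)$ for $0<\eps\le1$.
\end{lem}

\begin{proof}
We may assume $M\ge N$. The symbol $\fp$ will denote various continuous seminorms. Put $u_\eps=TG^\eps-G^\eps$. A change of variable gives
\begin{equation}\label{Teps}
TG^\eps(t)=\int\kappa(\sqrt\eps\,\tau)H(\tau)\cos(\tau\sqrt{\eps t})\,d\tau .
\end{equation}

We first consider $t\ge0$. Then $u_\eps(t)=r_\eps(\sqrt{\eps t})$, where $r_\eps$ is the cosine transform of $(\kappa(\sqrt\eps\,\tau)-1)H(\tau)$. The first factor vanishes for $|\tau|\le c\eps^{-1/2}$. Hence every Schwartz seminorm of the even function $r_\eps$ is bounded by $\eps^l\fp(G)$, for any $l$. Differentiation in $t$ replaces $r_\eps(v)$ by $\eps r_\eps'(v)/2v$, and $r\mapsto r'/2v$ is continuous on even Schwartz functions. Since $1+t\le\eps^{-1}(1+\eps t)$, we obtain
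\begin{equation}\label{pos}
(1+t)^N|u_\eps^{(j)}(t)|\le\eps^M\fp(G)\qquad(t\ge0,\ j\le M).
\end{equation}

Now let $t\le0$. The power series of $\cos\sqrt z$ shows that all its derivatives are bounded by $e^{\sqrt{|z|}}$. In \eqref{Teps} we have $\eps\tau^2\le1$ on the support of the integrand, so that
\[
|(TG^\eps)^{(M)}(t)|\le C\eps^Me^{\sqrt{|t|}}\int\tau^{2M}|H(\tau)|\,d\tau .
\]
We also have $|(G^\eps)^{(M)}|\le\eps^M\sup|G^{(M)}|$. By Taylor's formula at $0$, where \eqref{pos} applies,
\[
|u_\eps^{(j)}(t)|\le\eps^M\fp(G)(1+|t|)^Me^{\sqrt{|t|}}\qquad(t\le0,\ j\le N).
\]
The weight $e^{-2\sqrt{|t|}}$ absorbs this growth.
\end{proof}

\subsection{Several variables}

The linear forms $q_j^0$, $q_j^0+q_j^1$, $q_j^0+q_j^2$, $q_j^0+q_j^3$ ($1\le j<n$) are coordinates $t_1,\dots,t_D$ on $\R^D$. They are non-negative on $\cone$, so that $t_i\ge-CE$ on $\cone_E$. Let $T_i$ be the operator $T$ acting on the variable $t_i$, and let $\mathbf T=T_1\cdots T_D$. For $G\in\calS(\R^D)$, the function $\mathbf TG$ is entire and
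\begin{equation}\label{half}
|\mathbf TG(z)|\le C'e^{C\sqrt{|z|}},
\end{equation}
where $C'$ depends on $G$.

\begin{prop}\label{normal}
The formula $\calN(g)=[\mathbf T\hat g]$ defines a continuous linear map from $\calS(\R^D)$ to $\sF_n$, whose values are composite fields. For every $g$,
\[
\Pi(g_\eps)-\calN(g_\eps)=O(\eps^\infty)\quad\text{in }\sB_n .
\]
\end{prop}

\begin{proof}
With $G^\eps(q)=G(\eps q)$, we write
\[
\mathbf TG^\eps-G^\eps=\sum_{i=1}^DT_1\cdots T_{i-1}(T_i-1)G^\eps .
\]
In one variable, $|G^\eps|_N$ is bounded by $\eps^{-N}\fp(G)$, and so is $|TG^\eps|_N$ by Lemma~\ref{onedim}. All our seminorms are weighted suprema of derivatives. Thus, we can apply these estimates to one variable after the other, the remaining ones being parameters. In the $i$th term, the variable $t_i$ gives an arbitrarily high power of $\eps$, and each other variable costs at most $\eps^{-N}$. On $\cone_E$, the product of the weights $e^{2\sqrt{(t_i)_-}}$ is at most $e^{C\sqrt E}$. Therefore, for all $N$ and $M$,
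\begin{equation}\label{multi}
\|\mathbf TG^\eps-G^\eps\|_{E,N}\le\eps^Me^{C\sqrt E}\,\fp(G),
\end{equation}
where $\fp$ is a continuous seminorm on $\calS(\R^D)$ independent of $E$ and $\eps$.

Since $\rho>1/2$, the case $\eps=1$ shows that $\mathbf T$ is continuous from $\calS(\R^D)$ to $\sK$. By \eqref{half} and Lemma~\ref{entire}, $\calN(g)$ is a composite field. Finally, the Fourier transform of $g_\eps$ is $\hat g(\eps q)$, so that the last assertion follows from \eqref{multi} and \eqref{basic}.
\end{proof}

\section{Lorentz covariance}

The Lorentz transforms of $\calN(g)$ need not span a finite-dimensional space. In this section, we show that $\calN(g)$ is nevertheless a limit of tensor fields. We first reduce the problem to kernels given by a contour integral. Then we continue these integrals to the complex Lorentz group, and we expand them on its compact real form.

\subsection{Elementary kernels}

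Fix $a>1$ such that $\sigma=a/(1+a)<\rho$, and note that $\sigma>1/2$. Fix also an angle $\theta$ with $\pi/2a<\theta<\min(\pi/2,\pi/a)$. Let $\gamma_r$ be the positively oriented boundary of the sector $\{|\zeta|\le r,\ |\arg\zeta|\le\theta\}$. On its two sides we have $|e^{\zeta^{-a}}|=e^{-c|\zeta|^{-a}}$. This way of damping an integral near the vertex of a sector goes back to Carleman~\cite{Carleman}. We define
\begin{equation}\label{Wright}
F(z)=\frac{a}{2\pi i}\int_{\gamma_r}e^{-\zeta z}\,e^{\zeta^{-a}}\,\frac{d\zeta}{\zeta},
\end{equation}
which is one of Wright's generalized Bessel functions~\cite{Wright}. It is entire, real on the real axis, and independent of $r$ by Cauchy's theorem. The substitution $w=\zeta^{-a}$ turns $F(0)$ into the residue of $e^w/w$, so that $F(0)=1$.

For $|z|\ge1$, the choice $r=|z|^{-1/(1+a)}$ gives $|F^{(j)}(z)|\le C_je^{2|z|^\sigma}$. For $z\ge0$ we choose $r=1$, and we use $|e^{-\zeta z}|\le e^{-|\zeta|z\cos\theta}$ together with $|\zeta|z+|\zeta|^{-a}\ge z^\sigma$. This gives $|F^{(j)}(z)|\le C_je^{-cz^\sigma}$.

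Let $Q=q_1^0+\dots+q_{n-1}^0$. On $\cone_E$ we have $Q\ge c|q|-CE$. Hence, for $0\le\eta\le1$ and $q\in\cone_E$,
\begin{equation}\label{Fbound}
|F^{(j)}(\eta Q)|\le C_j\exp\big(CE^\sigma-c(\eta|q|)^\sigma\big).
\end{equation}
An \emph{elementary kernel} is a function $P(q)F(\eta Q)$, where $P$ is a polynomial and $0<\eta\le1$. By \eqref{Fbound} it belongs to $\sK$, and by Lemma~\ref{entire} it defines a composite field. If $K$ is elementary, then so is $K^*$.

\begin{lem}\label{dense}
If $K\in\sK$ is entire and $|K(z)|\le Ce^{C\sqrt{|z|}}$, then $K$ is a limit in $\sK$ of elementary kernels.
\end{lem}

\begin{proof}
By \eqref{Fbound} and the mean value theorem,
\[
\|KF(\eta Q)-K\|_{E,N}\le C\eta\,e^{CE^\sigma}\|K\|_{E,N+1}.
\]
Thus, $KF(\eta Q)\to K$ in $\sK$ as $\eta\to0$. Now fix $\eta$, and let $P_M$ be the Taylor polynomial of $K$ of degree $M$. Cauchy's inequalities give $|\partial^\alpha(K-P_M)(q)|\le C_\alpha2^{-M}e^{C\sqrt{|q|}}$. Since $\sigma>1/2$, the estimate \eqref{Fbound} yields
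\[
\|(K-P_M)F(\eta Q)\|_{E,N}\le C_{N,\eta}\,2^{-M}e^{CE^\sigma}.\qedhere
\]
\end{proof}

\subsection{Continuation to the extended tube}

Let $\tube_\pm=\{\xi\in\C^D:\pm\operatorname{Im}\xi_j\in V_+\text{ for all }j\}$, and let $d(\xi)$ be the distance from $\xi\in\tube_\pm$ to the boundary of $\tube_\pm$. Let $L_\C$ be the connected complex Lorentz group. The extended tube $\tube'=L_\C\tube_+$ is a connected open cone containing $\tube_\pm$. Its real points are the Jost points, at which $x_1,\dots,x_n$ are mutually spacelike~\cite[Ch.~2]{SW}. We use the following theorem of Streater~\cite{Streater}, in the form proved by Bros, Epstein and Glaser~\cite{BEG}. It requires no covariance of the function.

\begin{thm}\label{streater}
A function holomorphic in the union of $\tube_+$, $\tube_-$ and a complex neighbourhood of the Jost points has a single-valued holomorphic continuation to $\tube'$.
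\end{thm}

For $\xi\in\tube_+$, the function $q\mapsto e^{iq\cdot\xi}$ is a kernel. Given $f$ and $\Phi\in\sV_m$ of energy at most $E$, we put
\[
W(\xi)=[e^{iq\cdot\xi}](f)\Phi .
\]

\begin{lem}\label{continuation}
The function $W$ extends to a holomorphic map from $\tube'$ to $\sV_{m+n}$. For every compact set $Z\subset\tube'$ and every $N$ there is a constant $C$, independent of $E$, $f$ and $\Phi$, such that
\begin{equation}\label{Wbound}
\|W(r\xi)\|_{m+n,N}\le C\,r^{-N}E^Ne^{CrE}\,\|f\|_N\,\|\Phi\|_{m,N}\qquad(\xi\in Z,\ 0<r\le1).
\end{equation}
\end{lem}

\begin{proof}
\textbf{Step 1: an estimate for scalar functions.} Let $X_N$ be the space of pairs $(u_+,u_-)$ of functions holomorphic in $\tube_\pm$ which satisfy two conditions:
\begin{itemize}
\item[(a)] $d^N|u_\pm|$ is bounded on the bounded subsets of $\tube_\pm$;
\item[(b)] the boundary values of $u_+$ and $u_-$ coincide on the Jost points.
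\end{itemize}
The boundary values exist as distributions and depend continuously on $u_\pm$ for the seminorms given by (a)~\cite[Theorem~3.1.15]{Hormander}. Thus, $X_N$ is a Fr\'echet space. By the edge of the wedge theorem~\cite[Ch.~2]{SW} and Theorem~\ref{streater}, each pair is the restriction of a unique function $u$ holomorphic in $\tube'$. The map $(u_+,u_-)\mapsto u$ has a closed graph because $\tube'$ is connected, so it is continuous. In other words, there are $C$ and $R$, depending only on $Z$ and $N$, such that
\begin{equation}\label{cg}
\sup_Z|u|\le C\max_\pm\ \sup_{\xi\in\tube_\pm,\,|\xi|\le R}d(\xi)^N|u_\pm(\xi)| .
\end{equation}

\textbf{Step 2: the two orderings.} Put $W_+=W$ on $\tube_+$ and $W_-(\xi)=W(\check\xi)$ on $\tube_-$. Every $q\in\cone_E$ is within a distance $4nE$ of a point $q'\in\cone$, and $q'\cdot\operatorname{Im}\xi\ge d(\xi)|q'|$ for $\xi\in\tube_+$. Therefore, for $|\xi|\le R$,
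\[
\|e^{iq\cdot\xi}\|_{E,N}\le C_R\,E^Nd(\xi)^{-N}e^{4nE|\xi|}.
\]
By \eqref{basic}, the functions $W_\pm$ are holomorphic with values in $\sV_{m+n}$, and
\begin{equation}\label{tubebound}
\|W_\pm(\xi)\|_{m+n,N}\le C_R\,E^Nd(\xi)^{-N}e^{4nE|\xi|}\,\|f\|_N\,\|\Phi\|_{m,N}\qquad(|\xi|\le R).
\end{equation}
The boundary value of $W_+$, tested with $g$, is $\Pi(g;f)\Phi$. That of $W_-$ is the same product with the fields in the reverse order. By locality of $\phi$, they are equal when $g$ is supported in the Jost points.

\textbf{Step 3: the continuation.} Let $\ell$ be a linear form on $\sV_{m+n}$ with $|\ell|\le\|\cdot\|_{m+n,N}$. By Step~2, the functions $\xi\mapsto\ell(W_\pm(r\xi))$ form an element of $X_N$. Since $d(r\xi)=rd(\xi)$, the estimates \eqref{cg} and \eqref{tubebound} show that their continuation is bounded on $Z$ by the right hand side of \eqref{Wbound}, uniformly in $\ell$.

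Suppose that $W$ has been continued, as a vector-valued function, to a neighbourhood of a point of $\tube'$. These uniform bounds and Cauchy's inequalities show that its Taylor series converges in $\sV_{m+n}$ on every polydisc in $\tube'$ centred at that point. Hence $W$ continues along every path. The result is single-valued because the forms $\ell$ separate points, and \eqref{Wbound} follows from the Hahn--Banach theorem.
\end{proof}

By uniqueness of the continuation, $W(\xi)$ is bilinear in $(f,\Phi)$ and does not depend on the choice of $m$ and $E$.

\subsection{Tensor fields}

We shall repeatedly use the identity theorem in the following form. A holomorphic function on $L_\C$ vanishes if it vanishes on $L$, or on the compact real form $L_c\simeq SO(4)$.

\begin{prop}\label{holo}
Let $O=[K]$, where $K$ is elementary. Then $\Lambda\mapsto O^\Lambda$ extends to a holomorphic map from $L_\C$ to $\sF_n$. The adjoint of $O^\Lambda$ is $(O^*)^{\bar\Lambda}$, and $(O^\Lambda)^{\Lambda_0}=O^{\Lambda_0\Lambda}$ for $\Lambda_0\in L$.
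\end{prop}

\begin{proof}
Write $K=P(q)F(\eta Q)$. Let $\partial_P$ be the constant coefficient operator in $\xi$ such that $\partial_Pe^{iq\cdot\xi}=P(q)e^{iq\cdot\xi}$, and let $\xi_*=(i\eta e_0,\dots,i\eta e_0)$. For $\operatorname{Re}\zeta>0$, the point $\zeta\xi_*$ is in $\tube_+$ and $e^{iq\cdot\zeta\xi_*}=e^{-\zeta\eta Q}$. For $\Lambda\in L_\C$ and $0<r\le1$ we define
\begin{equation}\label{loop}
O^\Lambda(f)\Phi=\frac{a}{2\pi i}\int_{\gamma_r}e^{\zeta^{-a}}\,\big(\partial_P(W\circ\Lambda)\big)(\zeta\xi_*)\,\frac{d\zeta}{\zeta}.
\end{equation}

To estimate this integral, let $Z_0\subset\tube_+$ be a compact neighbourhood of the arc $\{e^{i\alpha}\xi_*:|\alpha|\le\theta\}$. When $\Lambda$ runs over a compact subset of $L_\C$, the sets $\Lambda Z_0$ stay in a compact set $Z\subset\tube'$. By \eqref{Wbound} and Cauchy's inequalities,
\[
\big\|\big(\partial_P(W\circ\Lambda)\big)(\zeta\xi_*)\big\|_{m+n,N}\le C\,|\zeta|^{-N-\deg P}E^Ne^{C|\zeta|E}\,\|f\|_N\,\|\Phi\|_{m,N}
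\]
for $0<|\zeta|\le1$ and $|\arg\zeta|\le\theta$. Thus, the integral converges at the vertex, it is holomorphic in $\Lambda$, and it is independent of $r$ by Cauchy's theorem. For $\Lambda\in L$, formula \eqref{Wright} shows that it is equal to $[K\circ\Lambda^{-1}](f)\Phi$, in agreement with our previous notation.

The point is that $r$ can be adapted to the energy. With $r=E^{-1/(1+a)}$ we have $rE=r^{-a}=E^\sigma$, so that
\[
\|O^\Lambda(f)\Phi\|_{m+n,N}\le Ce^{CE^\sigma}\|f\|_N\,\|\Phi\|_{m,N}.
\]
Since $\sigma<\rho$, the map $\Lambda\mapsto O^\Lambda$ is locally bounded with values in $\sB_n$. Cauchy's inequalities, applied for each $f$ and $\Phi$, then show that its Taylor series in local coordinates converge in $\sB_n$. Hence it is holomorphic.

For $\Lambda\in L$, the field $O^\Lambda$ lies in the closed subspace $\sF_n$. By the identity theorem in $\sB_n/\sF_n$, this remains true on $L_\C$. The last two assertions also hold for $\Lambda\in L$, and they extend in the same way.
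\end{proof}

\begin{prop}\label{tensor}
If $K\in\sK$ is entire and $|K(z)|\le Ce^{C\sqrt{|z|}}$, then $[K]$ is a limit in $\sB_n$ of composite tensor fields.
\end{prop}

\begin{proof}
By Lemma~\ref{dense}, we can assume that $K$ is elementary. Put $O=[K]$. Let $S^\lambda$ run over the irreducible representations of $L_c$, extended holomorphically to $L_\C$, and let $dk$ be the normalized Haar measure. We define
\[
O^\lambda_{ij}=\int_{L_c}S^\lambda_{ji}(k^{-1})\,O^k\,dk .
\]
By Proposition~\ref{holo}, this is an element of $\sF_n$. It has an adjoint in $\sF_n$, given by a similar integral of $(O^*)^{\bar k}$. The invariance of $dk$ gives, for $\Lambda\in L_c$,
\[
\int_{L_c}S^\lambda_{ji}(k^{-1})\,O^{\Lambda k}\,dk=\sum_lS^\lambda_{li}(\Lambda)\,O^\lambda_{lj}.
\]
Both sides are holomorphic in $\Lambda$, so the equality holds on $L$. There the left hand side is $(O^\lambda_{ij})^\Lambda$. Thus, $O^\lambda_{ij}$ is a tensor field.

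Finally, $k\mapsto O^k$ is a smooth function from $L_c$ to the Fr\'echet space $\sF_n$. Its Peter--Weyl series therefore converges in $\sF_n$. At the identity, it reads $O=\sum_\lambda\dim S^\lambda\sum_iO^\lambda_{ii}$.
\end{proof}

\section{The operator product expansion}

We can now collect the previous results to prove the theorems of the introduction. We then show that an infinite series cannot be avoided.

\subsection{Short distances}

\begin{proof}[Proof of Theorem~\ref{main1}]
Item (i) follows from the definition of composite fields and from Lemmas~\ref{domain} and~\ref{local}.

For item (ii), we expand $\calN$ in tensor fields. Let $\fp_1\le\fp_2\le\cdots$ be seminorms defining the topology of $\sB_n$, and let $(h_l)_{l\ge1}$ be the Hermite basis of $\calS(\R^D)$. This basis is absolute and $\calN$ is continuous. Hence $\calN(g)=\sum_l\langle h_l,g\rangle\calN(h_l)$, and
\[
\sum_l|\langle h_l,g\rangle|\,\big(1+\fp_j(\calN(h_l))\big)<\infty\qquad\text{for all }j.
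\]
By \eqref{half} and Proposition~\ref{tensor}, there are composite tensor fields $Y_{l,i}$, $i\ge1$, such that
\[
\fp_{l+i}\big(\calN(h_l)-Y_{l,i}\big)\le2^{-l-i}.
\]
Put $Y_{l,0}=0$, $O_{l,i}=Y_{l,i}-Y_{l,i-1}$ and $C_{l,i}(g)=\langle h_l,g\rangle$. For each $l$, the sum $\sum_i\fp_j(O_{l,i})$ is finite, and for $l\ge j$ it is at most $\fp_j(\calN(h_l))+2$. Therefore, after renumbering the pairs $(l,i)$,
\[
\calN(g)=\sum_kC_k(g)\,O_k,
\]
with absolute convergence in $\sB_n$.

By Proposition~\ref{normal} and Lemma~\ref{domain}, the expansion of Theorem~\ref{main1} holds in the topology of $\sD_{m+n}$ for $\Phi\in\sD_m$. This topology is finer than the norm topology. By Lemma~\ref{domain} again, every smeared composite field is continuous from $\sD_{m+n}$ to some $\sD_{m'}$, which proves the last assertion.
\end{proof}

\subsection{Finite distances and bound states}

\begin{proof}[Proof of Theorem~\ref{main2}]
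Fix $g$ and $E$. Choose $b\in\R^D$ so far inside $\cone$ that $\cone_E+b\subset\cone$. Put $G(q)=\hat g(q-b)$ and
\[
K_\eps(q)=(\mathbf TG^\eps)\big((q+b)/\eps\big).
\]
For each $\eps$, this kernel satisfies the hypotheses of Proposition~\ref{tensor}. Moreover,
\[
K_\eps(q)-\hat g(q)=(\mathbf TG^\eps-G^\eps)\big((q+b)/\eps\big),
\]
and the argument on the right lies in $\cone$ when $q\in\cone_E$. By \eqref{multi} at energy 1, we have $\|K_\eps-\hat g\|_{E,N}=O(\eps^\infty)$ for every $N$.

We apply this with $E=j$. By \eqref{basic} and Proposition~\ref{tensor}, there is a composite tensor field $O_j$ such that
\[
\|O_j(f)\Phi-\Pi(g;f)\Phi\|_{m+n,N}\le j^{-1}\|f\|_N\,\|\Phi\|_{m,N}
\]
for $m,N\le j$ and for all $f$ and $\Phi\in\sV_m$ of energy at most $j$. This is the first assertion.

Take now $\Phi=\Omega$. The closed span of the vectors $O(f)\Omega$ contains $\Pi(g;f)\Omega$ for all $n\ge2$, all $g$ and all $f$ of finite energy. It also contains $\Omega$ and $\phi(f)\Omega$. The corresponding functions $f(x)g(\xi)$ span a dense subspace of $\calS(\R^{4n})$, so this closed span is the whole Hilbert space by (W1).

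In particular, no nonzero one-particle subspace is orthogonal to all the vectors $O(f)\Omega$. Some composite tensor field therefore has a nonzero matrix element between it and the vacuum, which is the definition of an interpolating field.
\end{proof}

\subsection{A counterexample to finite truncation}

In the theories considered by Bostelmann~\cite{Bostelmann}, finitely many fields describe a product up to any given power of $\eps$. The Wightman axioms do not even imply this for the divergent part.

\begin{prop}
There are a scalar Wightman field and functions $g\in C_c^\infty(\R^4)$ and $f\in\sS$ with the following property, for $n=2$. There is no finite sum $\sum_jc_j(\eps)\Psi_j$, with arbitrary vectors $\Psi_j$ and functions $c_j$, whose difference with $\Pi(g_\eps;f)\Omega$ stays bounded as $\eps\to0$.
\end{prop}

\begin{proof}
Choose distinct numbers $\Delta_k\in[2,3]$, $k\ge1$. Let $A_k$ be independent generalized free fields with K\"all\'en--Lehmann measures $\mu^{\Delta_k-2}d\mu$, where $\mu$ is the squared mass. At spacelike separation, the two-point function $w_k(\xi)$ of $A_k$ is a positive multiple of $(-\xi\cdot\xi)^{-\Delta_k}$. We put
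\[
\phi=\sum_k2^{-k}:\!A_k^2\!:\,.
\]
For each $l$, the truncated $l$-point distributions of the fields $:\!A_k^2\!:$ form a bounded set of $\calS'$. Those of $\phi$ are their sums with the weights $2^{-kl}$. Thus, $\phi$ is a Wightman field, acting on a subspace of the joint Fock space.

Let $g\ge0$ be nonzero and supported in the spacelike vectors, and let $f$ have finite energy with $\hat f(0)\ne0$. Put $\Theta_k=\,:\!A_k^2\!:\!(f)\,\Omega$, which is a nonzero vector of the Fock space. By Wick's theorem,
\[
\langle\Theta_k,\Pi(g_\eps;f)\Omega\rangle=4^{1-k}\int g_\eps(\xi)\,w_k(\xi)\,M_k(\xi)\,d\xi,
\]
where
\[
M_k(\xi)=\int f(x)\,\langle\Theta_k,:\!A_k(x-\xi/2)A_k(x+\xi/2)\!:\Omega\rangle\,dx .
\]
The function $M_k$ is smooth and $M_k(0)=\|\Theta_k\|^2$. Hence this matrix element is asymptotic to a positive multiple of $\eps^{-2\Delta_k}$. Since the $\Delta_k$ are distinct, these functions of $\eps$ are linearly independent modulo bounded functions. A finite expansion would confine them to a finite-dimensional space modulo bounded functions, which is a contradiction.
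\end{proof}

\section{Conclusion}

We have shown that the Wightman axioms imply an operator product expansion, provided that ultradistributions and infinite series are admitted. The spectrum condition gives the composite fields, locality makes it possible to choose them Lorentz covariant, and there are enough of them to create a dense set of states from the vacuum.

Three questions are not treated here. The first is to determine when the composite fields can be chosen tempered. Our method stops at Gevrey order two, because a non-constant entire function of order less than $1/2$ cannot be bounded on a half-line. The second is to expand products of the composite fields themselves, which is needed to formulate the associativity condition of Hollands and Wald~\cite{HW1}. The third is to order the series by scaling dimension when this is possible. Our coefficients $C_k$ are the same in all theories, and the singularities are carried by the infinite sum.

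\end{document}
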